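\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Spin}{Spin}
\def\CC{\mathbb C}\def\FF{\mathbb F}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cD{\mathcal D}\def\cF{\mathcal F}
\renewcommand{\theenumi}{$(\roman{enumi})$}\renewcommand{\labelenumi}{\theenumi}

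\title[Free actions of compact Lie groups on products of spheres]{Dimension functions and free actions of compact Lie groups on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact Lie group acts freely and smoothly on a product of spheres. For the classical groups and for $G_2$ we show that the least number of spheres needed for a free action on a finite complex is equal to the rank, which is the equality conjectured by Benson and Carlson for finite groups. The proof realizes shifted dimension functions by equivariant spherical fibrations that in general do not come from vector bundles. We give applications to discrete subgroups of Lie groups and to fusion systems.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact Lie group and let $V$ be an orthogonal representation of $G$. The dimension function of $V$ assigns to each closed subgroup $K$ the integer $(\Dim V)(K)=\dim V^K$. It determines which subgroups have fixed points on the unit sphere $S(V)$. Nonlinear actions realize many more functions. For a finite group, Reeh and Yal\c{c}{\i}n \cite{RY} prove that every monotone Borel--Smith function on the subgroups of prime power order has a multiple which is the dimension function of a finite $G$-complex homotopy equivalent to a sphere.

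A main reason for realizing such functions is to construct free actions on products of spheres. Following Adem and Smith \cite{AS}, one builds a tower of equivariant spherical fibrations, choosing the dimension functions of the fibres so that the isotropy groups shrink at each stage. The \emph{homotopy rank} $h(G)$ is the least $k$ such that $G$ acts freely on a finite $G$-CW-complex homotopy equivalent to a product of $k$ spheres, and is infinite if there is no such action. The \emph{rank} $\rk(G)$ is the largest $r$ such that $(\ZZ/p)^r\leq G$ for some prime $p$. Benson and Carlson \cite{BC} conjectured that $h(G)=\rk(G)$ for finite groups; see \cite{HY} for a recent survey of related work. For groups of positive dimension, even the finiteness of $h(G)$ is a problem.

\begin{question}\label{ques:main}
Does every compact Lie group act freely on a product of spheres? If so, how many spheres are needed?
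\end{question}

Free actions of compact Lie groups on products of spheres were studied by Oliver \cite{Oliver}. He showed that every finite group has such an action. He also showed that $A_4$ has no free action on $(S^n)^k$ that is trivial on homology. Thus a group containing $SO(3)$, such as $U(n)$ for $n\geq3$, can act freely only if the spheres have different dimensions. For $SO(3)$ itself there are actions on two spheres; see \cite{Oliver} and \cite{RSY}. The unitary group acts freely on Stiefel manifolds, but these are twisted products of spheres. Adem, Davis and \"Unl\"u \cite{ADU} used them to construct actions of finite subgroups of $U(n)$. Later \"Unl\"u and Yal\c{c}{\i}n \cite{UY} proved that $h(G)\leq n$ for every \emph{finite} subgroup $G\leq U(n)$, and Davis \cite{Davis} deduced that every finite group acts freely, smoothly and homologically trivially on a product of spheres. We know of no earlier answer to Question \ref{ques:main} for the unitary groups themselves.

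\begin{thmIntro}\label{thm:A}
Every compact Lie group acts freely and smoothly on a product of spheres. More precisely, $U(n)$, and hence each of its closed subgroups, acts freely and smoothly on a product of $n+1$ spheres with its standard smooth structure.
\end{thmIntro}

This is proved as Theorem \ref{thm:smooth}. For actions on finite complexes we find the exact number of spheres for all the classical groups.

\begin{thmIntro}\label{thm:B}
If $G$ is one of
\[U(n),\ SU(n),\ Sp(n),\ O(n),\ SO(n),\ G_2,\ \Spin(7),\ \Spin(8),\ \Spin(9),\]
then $h(G)=\rk(G)$, and $G$ acts freely on a closed topological manifold homotopy equivalent to a product of $\rk(G)$ spheres. If $G$ is any simply connected compact Lie group with a maximal torus of dimension $\ell$, then $\ell\leq h(G)\leq 31\ell$.
\end{thmIntro}

This combines Theorems \ref{thm:classical} and \ref{thm:linear} with Proposition \ref{prop:top}. Both results rest on the following realization theorem for the shifted dimension function $\Dim V-j$.

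\begin{thmIntro}\label{thm:C}
Let $X$ be a finite $G$-CW-complex, and let $0\leq j<\dim V$. Suppose that $\Dim V-j$ is nonnegative on the isotropy groups of $X$. Then there are an integer $M\geq1$ and a $G$-fibration $E\to X$ whose fibres are representation spheres with dimension function $M(\Dim V-j)$, such that $E$ is a finite $G$-CW-complex and the underlying spherical fibration is trivial.
\end{thmIntro}

We prove a more precise statement as Theorem \ref{thm:realize}. The choice of fibres is the one made for finite groups in \cite{UY}. There the fibration is built cell by cell, and each obstruction is killed by taking fibre joins, because it lies in a finite group. When $G$ has positive dimension these obstruction groups are in general infinite. The corresponding statement for vector bundles, which for finite groups is due to L\"uck and Oliver \cite{LO}, is in fact false (Example \ref{ex:nobundle}). We start instead from the fibration $X\times S(V^{\oplus M})$, which exists globally, and desuspend it. A nonzero obstruction can occur only where $\Dim V-j$ vanishes. On that part of $X$ it is the stable fibre homotopy class of a nonequivariant vector bundle, which has finite order.

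Our results concern groups of positive dimension, and add little to what is known for finite groups. We do not determine $h(G)$ for every compact Lie group, and the smooth actions use one more sphere than the actions on finite complexes.

Section \ref{sect:fibrations} recalls the facts we need about equivariant fibrations, and Section \ref{sect:suspension} contains a suspension theorem for self-equivalences of representation spheres. Theorem \ref{thm:C} is proved in Section \ref{sect:realize}. We estimate the homotopy rank in Section \ref{sect:rank} and pass to manifolds in Section \ref{sect:manifolds}. Applications to noncompact groups and to fusion systems are given in Section \ref{sect:applications}.

\section{Equivariant spherical fibrations}
\label{sect:fibrations}

Throughout, $G$ is a compact Lie group and subgroups are closed. We write $MV$ for $V^{\oplus M}$. Dimensions of representations are real dimensions.

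A $G$-map is an \emph{equivalence} if it is a weak equivalence on all fixed point sets. By Elmendorf's theorem \cite{Elmendorf}, the homotopy theory of $G$-spaces is that of presheaves of spaces on the topological orbit category of $G$. All pullbacks and pushouts below are homotopy pullbacks and pushouts, so any $G$-map $E\to Y$ may be regarded as a $G$-fibration. If $y\in Y^K$, the pullback of $E$ along the corresponding map $G/K\to Y$ has the form $G\times_KZ$ for a $K$-space $Z$. We call $Z$ the \emph{fibre} at $y$. Up to equivalence it depends only on the path component of $y$ in $Y^K$.

The fibrewise join $E*_YE'$ is the pushout of $E\leftarrow E\times_YE'\to E'$. Its formation commutes with pullback. For $G$-vector bundles we have $S(\xi)*_YS(\eta)\simeq S(\xi\oplus\eta)$. The $m$-fold fibrewise suspension is
\[\Sigma^m_YE=E*_Y(Y\times S^{m-1}),\]
where $G$ acts trivially on $S^{m-1}$.

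Let $\Fib(Y)$ be the moduli space of $G$-fibrations over $Y$ and equivalences between them. Let $\hAut_K(Z)$ be the monoid of self-equivalences of a $K$-CW-complex $Z$. The following is descent in a presheaf category \cite[Theorem 6.1.3.9]{Lurie}. It is a form of Waner's classification of equivariant fibrations \cite{Waner}.

\begin{fact}\label{fact:descent}
The functor $Y\mapsto\Fib(Y)$ takes homotopy colimits of $G$-spaces to homotopy limits. The space $\Fib(G/K)$ is the moduli space of $K$-spaces, and its component containing $Z$ is $B\hAut_K(Z)$.
\end{fact}

By \cite{Illman}, the sphere $S(U)$ of a $K$-representation $U$ is a finite $K$-CW-complex. A cell $K/L\times D^k$ of it satisfies $k\leq\dim S(U)^L$.

\begin{lemma}\label{lem:finite}
Let $X$ be a finite $G$-CW-complex and let $E\to X$ be a $G$-fibration whose fibre at each $x$ is a $G_x$-representation sphere $S(U_x)$. Then $E$ is equivalent to a finite $G$-CW-complex, each of whose isotropy groups is conjugate to an isotropy group of some $S(U_x)$.
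\end{lemma}

\begin{proof}
Suppose that $Y'$ is obtained from a subcomplex $Y$ by attaching a cell $G/K\times D^i$, and let $Z$ be the fibre at an interior point with isotropy group $K$. Then $E|_{Y'}$ is the pushout of
\[E|_Y\longleftarrow (G\times_KZ)\times S^{i-1}\longrightarrow (G\times_KZ)\times D^i.\]
The space $G\times_KZ$ is a finite $G$-CW-complex whose isotropy groups are the conjugates of those of $Z$. The lemma follows by cellular approximation and induction on the number of cells.
\end{proof}

\section{Suspension of self-equivalences}
\label{sect:suspension}

A map is \emph{$c$-connected} if its homotopy fibres are $(c-1)$-connected. We need a special case of the equivariant Freudenthal theorem. Since we suspend only by trivial representations, no gap condition between different fixed point sets is required.

\begin{lemma}\label{lem:suspension}
Let $K$ be a compact Lie group and let $U$ be a representation with $u=\dim U^K\geq3$. For every $m\geq1$, the suspension map
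\[B\hAut_K(S(U))\longrightarrow B\hAut_K(S(U\oplus\RR^m))\]
is $(u-1)$-connected.
\end{lemma}

\begin{proof}
It is enough to treat $m=1$. Put $Z=S(U)$, and let $P$ be the $K$-space of paths in $\Sigma Z$ from the south pole to the north pole. Suspension of maps factors as
\[\Map_K(Z,Z)\xrightarrow{\ \alpha\ }\Map_K(Z,P)\xrightarrow{\ \beta\ }\Map_K(\Sigma Z,\Sigma Z).\]

For $L\leq K$, the fixed set $Z^L$ is a sphere of dimension $n_L\geq u-1$. By Freudenthal's theorem the map $Z^L\to P^L\simeq\Omega S^{n_L+1}$ is $(2n_L-1)$-connected. The cells of $Z$ have the form $K/L\times D^k$ with $k\leq n_L$. By induction on the cells, $\alpha$ has connectivity at least $\min_L(n_L-1)\geq u-2$.

The map $\beta$ is the inclusion of a fibre of evaluation at the two poles. The target of this evaluation is $(\Sigma Z)^K\times(\Sigma Z)^K=S^u\times S^u$, so $\beta$ is $(u-1)$-connected.

Thus $\beta\alpha$ is a $(u-2)$-connected map of monoids. As $u\geq3$, it is an isomorphism on $\pi_0$, and so it identifies the invertible components. Passing to classifying spaces raises the connectivity by one.
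\end{proof}

Taking $K=1$ gives the first part of the next lemma. The second part is Atiyah's finiteness theorem for $J$-groups \cite{Atiyah}.

\begin{lemma}\label{lem:J}
Let $B$ be a finite CW-complex of dimension at most $D$.
\begin{enumerate}
\item A stably trivial fibration over $B$ with fibre $S^{u-1}$, where $u\geq D+3$, is trivial.
\item For every vector bundle $\zeta$ of positive rank over $B$, there is an integer $M_1\geq1$ such that $S(M\zeta)$ is fibre homotopy trivial for all positive multiples $M$ of $M_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $(u-1)$-connected map is injective on homotopy classes of maps from $B$, which proves $(i)$. The classifying space for stable spherical fibrations has finite homotopy groups. Hence the stable classes over $B$ form a finite group under join. Let $M_1\geq D+3$ be a multiple of its order, and apply $(i)$.
\end{proof}

\section{Realizing shifted dimension functions}
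\label{sect:realize}

Fix a representation $V$ of $G$ and an integer $j$ with $0\leq j<\dim V$. For a subgroup $K$ with $\dim V^K\geq j$, let $W_K$ be the $K$-representation determined by
\[W_K\oplus\RR^j\cong V|_K.\]
If $L\leq K$, then $W_K|_L\cong W_L$ and $\dim W_K^L=\dim V^L-j$.

\begin{theorem}\label{thm:realize}
Let $X$ be a finite $G$-CW-complex such that $\dim V^{G_x}\geq j$ for all $x\in X$. There is an integer $M_0\geq1$ such that, for every positive multiple $M$ of $M_0$, there is a $G$-fibration $E\to X$ with the following properties.
\begin{enumerate}
\item The fibre at $x$ is $S(MW_{G_x})$.
\item There is an equivalence $\Sigma_X^{Mj}E\simeq X\times S(MV)$ of $G$-fibrations over $X$.
\item $E$ is a finite $G$-CW-complex. Every isotropy group $L$ of $E$ has a fixed point in $X$ and satisfies $\dim V^L>j$.
\item After forgetting the action, $E\simeq X\times S^{M(\dim V-j)-1}$ over $X$.
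\end{enumerate}
\end{theorem}

\begin{proof}
For $j=0$ take $E=X\times S(MV)$ and apply Lemma \ref{lem:finite}. Assume now that $j\geq1$. Let $D$ be the largest value of $i+\dim G/K$ over the cells $G/K\times D^i$ of $X$. Then $X/G$ is a finite complex of dimension at most $D$, and the underlying space of $X$ is homotopy equivalent to one.

\emph{Step 1: the locus where $\Dim V-j$ vanishes.} Let
\[A=\{x\in X\mid \dim V^{G_x}=j\}.\]
The isotropy group of a point in the boundary of a cell contains the isotropy group of an interior point. Since $j$ is a lower bound for $\dim V^{G_x}$, it follows that $A$ is a subcomplex.

For $a\in A$ put $F_a=V^{G_a}$. Consider the characteristic map $G/K\times D^i\to A$ of a cell, and let $a$ be the image of $(gK,y)$. Then $F_a\subseteq gV^K$, and these subspaces are equal because both have dimension $j$. So $a\mapsto F_a$ is continuous on each closed cell, and it defines a $G$-subbundle $F\subseteq A\times V$ of rank $j$.

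The isotropy groups act trivially on the fibres of $F$. By equivariant local triviality, $\bar F=F/G$ is therefore a vector bundle over $A/G$, and $F$ is its pullback. Choose $M_0\geq D+3$ as in Lemma \ref{lem:J}$(ii)$ for $\bar F$. Let $M$ be a positive multiple of $M_0$, and put $m=Mj$. Pulling back a fibre homotopy trivialization of $S(M\bar F)$ gives an equivalence of $G$-fibrations
\[A\times S^{m-1}\simeq S(MF).\]
Set $E_A=S(MF^\perp)$. Its fibre at $a\in A^K$ is $S(MW_K)$, and we have an equivalence
\begin{equation}\label{eq:start}
\Sigma^m_AE_A\simeq S(MF^\perp)*_AS(MF)\simeq A\times S(MV).
\end{equation}

\emph{Step 2: the space of desuspensions.} Let $Y$ be a $G$-space admitting a $G$-map to $X$. Let $\Fib_W(Y)\subseteq\Fib(Y)$ be the union of the components formed by those fibrations whose fibre at $y$ is $S(MW_K)$, for all subgroups $K$ and all $y\in Y^K$. Define $\cD(Y)$ to be the homotopy fibre of
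\[\Sigma^m_Y\colon\Fib_W(Y)\longrightarrow\Fib(Y)\]
over $Y\times S(MV)$. A point of $\cD(Y)$ is a fibration satisfying $(i)$ together with an equivalence as in $(ii)$. In particular, \eqref{eq:start} gives a point of $\cD(A)$.

Suspension commutes with pullback, and the condition on fibres can be checked on the pieces of a homotopy colimit. By Fact \ref{fact:descent}, the functor $\cD$ therefore takes homotopy colimits to homotopy limits, and $\cD(G/K)$ is the homotopy fibre of
\[B\hAut_K(S(MW_K))\longrightarrow B\hAut_K(S(MW_K\oplus\RR^m)).\]
If $\dim V^K>j$, then $\dim(MW_K)^K\geq M$. In this case Lemma \ref{lem:suspension} shows that $\cD(G/K)$ is $(M-2)$-connected.

\emph{Step 3: extension over the remaining cells.} Suppose that $A\subseteq Y\subset Y'\subseteq X$, where $Y'$ is obtained from $Y$ by attaching a cell $G/K\times D^i$. There is a homotopy pullback square
\[\begin{array}{ccc}
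\cD(Y')&\longrightarrow&\cD(G/K)\\
\downarrow&&\downarrow\\
\cD(Y)&\longrightarrow&\Map(S^{i-1},\cD(G/K)),
\end{array}\]
in which the right-hand map is the inclusion of the constant maps. The cell is not in $A$, so $\dim V^K>j$. Since $i\leq D\leq M-3$, the space $\cD(G/K)$ is nonempty and every map from $S^{i-1}$ to it is homotopic to a constant map. Hence $\cD(Y')$ is nonempty whenever $\cD(Y)$ is. By induction $\cD(X)$ is nonempty, which gives a fibration $E$ satisfying $(i)$ and $(ii)$.

\emph{Step 4: the remaining properties.} By Lemma \ref{lem:finite} we may take $E$ to be a finite $G$-CW-complex. Each of its isotropy groups is conjugate to a subgroup $L$ of some $G_x$ with $W_{G_x}^L\neq0$, and this means that $\dim V^L>j$. This proves $(iii)$. By $(ii)$, the underlying spherical fibration of $E$ is stably trivial. Its fibre is $S^{u-1}$ with $u=M(\dim V-j)\geq D+3$, so it is trivial by Lemma \ref{lem:J}$(i)$.
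\end{proof}

When $G$ is finite, a multiple of the family $(W_K)$ is the family of fibres of a $G$-vector bundle over $X$ by \cite{LO}. This fails in positive dimension, so it is essential to work with fibrations.

\begin{example}\label{ex:nobundle}
Let $G=U(n)$ with $n\geq3$, and let $V=\CC^n$ and $j=2$. The sphere $X=S(NV)$ satisfies the hypothesis of Theorem \ref{thm:realize}. We claim that if $N\geq3$, then for no $M\geq1$ is there a real $G$-vector bundle $\xi$ over $X$ with fibres $MW_{G_x}$.

Suppose that $\xi$ exists. By the Gysin sequence the map $R(G)\to K_G(X)$ is onto. So the class of $\xi\otimes\CC$ comes from a symmetric Laurent polynomial $f(z_1,\dots,z_n)$. Restrict to the maximal torus $T$ and to the subsphere $S(Nz_1)$, whose $T$-equivariant $K$-theory is $R(T)/(1-z_1)^N$. The subtorus $\ker z_1$ acts trivially on this sphere. Its weights on the fibres of $\xi\otimes\CC$ are $z_2^{\pm1},\dots,z_n^{\pm1}$, each with multiplicity $M$. Using the symmetry in $z_2,\dots,z_n$, we get
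\[f\equiv\sum_{i=2}^n\bigl(a(z_1)z_i+b(z_1)z_i^{-1}\bigr)\pmod{(1-z_1)^N},\qquad a(1)=b(1)=M.\]
Now exchange $z_1$ and $z_2$, and compare the two expressions modulo $(1-z_1)^N$ and $(1-z_2)^N$. The coefficients of $z_3^{\pm1}$ give $a(z_1)\equiv a(z_2)$ and $b(z_1)\equiv b(z_2)$, so $a\equiv b\equiv M$. The terms not involving $z_3,\dots,z_n$ then give
\[M(z_1+z_1^{-1})\equiv M(z_2+z_2^{-1}).\]
Setting $z_2=1$, we find that $M(1-z_1)^2$ is divisible by $(1-z_1)^N$, a contradiction.
\end{example}

\section{The homotopy rank of compact Lie groups}
\label{sect:rank}

\begin{definition}
For a representation $V$ and a nonempty finite $G$-CW-complex $X$, let $s(V,X)$ be the number of distinct integers of the form $\dim V^K$, where $K$ has a fixed point in $X$ and acts nontrivially on $V$. We write $s(V)$ when $X$ is a point.
\end{definition}

\begin{prop}\label{prop:tower}
There is a finite $G$-CW-complex
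\[X'\simeq X\times S^{n_1}\times\dots\times S^{n_s},\qquad s\leq s(V,X),\]
whose isotropy groups have fixed points in $X$ and act trivially on $V$. The $n_i$ can be taken odd and arbitrarily large. In particular, $h(G)\leq s(V)$ if $V$ is faithful.
\end{prop}

\begin{proof}
Let $j$ be the minimum of $\dim V^{G_x}$ over $x\in X$. If $j=\dim V$, take $X'=X$. Otherwise apply Theorem \ref{thm:realize} with $M$ large and even. By part $(iii)$ we have $s(V,E)<s(V,X)$, since the value $j$ no longer occurs. By part $(iv)$, $E$ is homotopy equivalent to the product of $X$ with one sphere. Now use induction on $s(V,X)$.
\end{proof}

For lower bounds we use VandeBogert's solution of Carlsson's conjecture at the prime $2$.

\begin{theorem}[VandeBogert \cite{VB}]\label{thm:VB}
If $(\ZZ/2)^r$ acts freely on a nonempty finite CW-complex $X$, then $\dim H^*(X;\FF_2)\geq2^r$.
\end{theorem}

Let $X$ be a finite free $G$-CW-complex and let $H\leq G$. Then $X/H$ is a bundle over $X/G$ with fibre $G/H$, so it has the homotopy type of a finite complex. Hence $X$ is $H$-homotopy equivalent to a finite free $H$-CW-complex. It follows that $h(G)\geq r$ whenever $G$ contains $(\ZZ/2)^r$.

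\begin{theorem}\label{thm:classical}
The homotopy rank and the rank are both given by the following table.
\[\begin{array}{c|ccccc}
G&U(n),\,Sp(n),\,O(n)&SU(n),\,SO(n)&G_2&\Spin(7)&\Spin(8),\,\Spin(9)\\\hline
h(G)&n&n-1&3&4&5
\end{array}\]
\end{theorem}

\begin{proof}
We begin with the upper bounds. For $U(n)$, $Sp(n)$ and $O(n)$, let $V$ be the standard representation. Every fixed subspace is a subspace over the relevant division algebra, so $s(V)\leq n$. A subgroup of $SU(n)$ or $SO(n)$ that fixes a hyperplane pointwise is trivial, so for these groups $s(V)\leq n-1$.

The group $G_2$ acts on the octonions by automorphisms. A fixed subspace is a division subalgebra, so a proper one has dimension $1$, $2$ or $4$. Thus $s(V)\leq3$.

For $\Spin(7)$ let $V=\Delta_7$ be the $8$-dimensional spin representation. The group is transitive on $S(\Delta_7)$ with isotropy group $G_2$, which acts on $\Delta_7$ as on the octonions. So a proper fixed subspace has dimension $0$, $1$, $2$ or $4$, and $s(V)\leq4$.

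The group $\Spin(9)$ is transitive on the unit sphere $X=S^{15}$ of its spin representation, with isotropy group $\Spin(7)$. The vector representation $V=\RR^9$ restricts to this subgroup as $\RR\oplus\Delta_7$. Hence $s(V,X)\leq4$, and Proposition \ref{prop:tower} gives a free action on five spheres. It restricts to $\Spin(8)$.

For the lower bounds, the diagonal matrices with entries $\pm1$ form a subgroup $(\ZZ/2)^n$ of $U(n)$, $Sp(n)$ and $O(n)$. Those of determinant one form a subgroup $(\ZZ/2)^{n-1}$ of $SU(n)$ and $SO(n)$. Changing the signs of three standard generators of the octonions gives $(\ZZ/2)^3\leq G_2$. Adjoining the centres of $\Spin(7)$ and $\Spin(8)$ gives $(\ZZ/2)^4\leq\Spin(7)$ and $(\ZZ/2)^5\leq\Spin(8)\leq\Spin(9)$.

Theorem \ref{thm:VB} now shows that $h(G)$ and the $2$-rank of $G$ are both as stated. At odd primes the $p$-rank of each of these groups is the dimension of a maximal torus, which is at most the $2$-rank.
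\end{proof}

\begin{theorem}\label{thm:linear}
Let $G$ be connected, with a maximal torus of dimension $\ell$. Then $\ell\leq h(G)\leq\dim G+\ell$. If $G$ is simply connected, then $h(G)\leq31\ell$.
\end{theorem}

\begin{proof}
The lower bound holds because $G$ contains $(\ZZ/2)^\ell$. Apply Proposition \ref{prop:tower} to the adjoint representation. This gives an action on at most $\dim G$ spheres whose isotropy groups lie in the centre $Z$. Since $Z$ lies in a maximal torus, its character group has $\ell$ generators. Each generator is the central character of an irreducible complex representation $U_i$ of $G$, and $Z$ acts freely on $S(U_1)\times\dots\times S(U_\ell)$. Taking the product with these spheres gives a free action, on a finite complex by Lemma \ref{lem:finite}.

A simply connected group is a product of simple ones, and $h(G\times G')\leq h(G)+h(G')$. So for the last statement we may assume that $G$ is simple. Theorem \ref{thm:classical} covers $SU(n)$, $Sp(n)$ and $G_2$. For $\Spin(n)$, the vector representation reduces the isotropy groups to the kernel $\ZZ/2$ with at most $n-1$ spheres, and this kernel acts freely on the sphere of a spin representation. So $h(\Spin(n))\leq n\leq2\ell+1$. The groups $F_4$, $E_6$, $E_7$ and $E_8$ have faithful complex representations of complex dimensions $26$, $27$, $56$ and $248$. These numbers bound $s(V)$, and each is at most $31\ell$.
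\end{proof}

\section{Actions on manifolds}
\label{sect:manifolds}

The next proposition is a standard thickening argument. For finite groups it is the method of Davis \cite{Davis}.

\begin{prop}\label{prop:thicken}
Let $X$ be a finite free $G$-CW-complex homotopy equivalent to a product $\Pi$ of spheres of dimension at least $2$. Then $G$ acts freely and smoothly on $\Pi\times S^N$ for every sufficiently large $N$.
\end{prop}

\begin{proof}
Embed a finite simplicial complex homotopy equivalent to $X/G$ in $\RR^k$, with $k$ large, and let $R$ be a smooth compact regular neighbourhood. The inclusion $\partial R\to R$ is $2$-connected. The principal bundle $X\to X/G$ corresponds to a smooth principal $G$-bundle $P\to R$. Then $P\simeq\Pi$, and both $P$ and $\partial P$ are simply connected. The manifold $P$ is parallelizable, since $R$ is parallelizable and the vertical tangent bundle is trivial.

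For large $k$, a homotopy equivalence $\Pi\to P$ is homotopic to an embedding in the interior. Its normal bundle is stably trivial and has rank greater than $\dim\Pi$, so it is trivial. Let $T\cong\Pi\times D^{N+1}$ be a tubular neighbourhood, where $N=k+\dim G-\dim\Pi-1$, and let $C$ be the closure of $P\setminus T$.

By general position $C$ is simply connected, and by excision $H_*(C,\partial T)=H_*(P,T)=0$. Both boundary components of $C$ are simply connected, so $C$ is an $h$-cobordism. By the $h$-cobordism theorem, $\partial P$ is diffeomorphic to $\partial T=\Pi\times S^N$. The group $G$ acts freely and smoothly on $\partial P$.
\end{proof}

\begin{theorem}\label{thm:smooth}
Every compact Lie group acts freely and smoothly on a product of spheres. A closed subgroup of $U(n)$ acts in this way on a product of $n+1$ spheres, whose dimensions may be taken odd and arbitrarily large.
\end{theorem}

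\begin{proof}
By Proposition \ref{prop:tower} and Theorem \ref{thm:classical}, the group $U(n)$ acts freely on a finite complex homotopy equivalent to a product of $n$ spheres of large odd dimension. Apply Proposition \ref{prop:thicken} and restrict the action. Every compact Lie group embeds in some $U(n)$.
\end{proof}

\begin{remark}
These actions extend to the connected group $U(n)$, so every group element acts by a diffeomorphism isotopic to the identity. Since the spheres can be arbitrarily highly connected, every principal $G$-bundle over a finite complex is pulled back from one whose total space is a product of $n+1$ spheres.
\end{remark}

The extra sphere is not needed in the topological category.

\begin{prop}\label{prop:top}
Each group $G$ in Theorem \ref{thm:classical} acts freely on a closed topological manifold homotopy equivalent to a product of $\rk(G)$ spheres.
\end{prop}

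\begin{proof}
Since $O(n)\leq U(n)$, we may assume that $G$ is connected. Let $X$ be the free complex constructed in Theorem \ref{thm:classical}, with spheres of large dimension. Then $B=X/G$ is simply connected.

We use two facts about a fibration of finite complexes \cite{Gottlieb, Klein}. First, the total space is a Poincar\'e complex if and only if the base and the fibre are. Second, the Spivak fibration of the total space is stably the pullback of that of the base, minus the fibrewise tangent fibration. The latter is the vertical tangent bundle when the fibration is a bundle of closed smooth manifolds. When the fibration is spherical, it is stably the pullback of the fibration itself.

Let $Q$ be a closed smooth free $G$-manifold whose connectivity exceeds $\dim B$, for instance a Stiefel manifold, and put $Y=X\times_GQ$. The map $Y\to Q/G$ is a tower of spherical fibrations. By Theorem \ref{thm:realize}$(ii)$, each is stably the sphere bundle of a vector bundle. So $Y$ is a Poincar\'e complex whose Spivak fibration comes from a vector bundle.

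On the other hand, $Y\to B$ is a bundle with fibre $Q$ and structure group $G$, and it has a section. Hence $B$ is a Poincar\'e complex. Restricting along the section shows that its Spivak fibration also comes from a vector bundle. By simply connected surgery \cite{Browder}, a simply connected Poincar\'e complex of dimension at least $5$ with this property is homotopy equivalent to a closed topological manifold. Pull the principal bundle $X\to B$ back to this manifold.
\end{proof}

\section{Applications to discrete groups and fusion systems}
\label{sect:applications}

Inducing from a maximal compact subgroup extends Theorem \ref{thm:smooth} to noncompact groups. No bound on the orders of finite subgroups is needed.

\begin{theorem}
Let $L$ be a Lie group with finitely many components. Suppose that a maximal compact subgroup $K$ embeds in $U(n)$, and put $d=\dim L/K$. There is a product $\Pi$ of $n+1$ spheres such that $L$ acts smoothly, freely and properly on $\Pi\times\RR^d$ with compact quotient. In particular, every discrete subgroup $\Gamma\leq L$ acts freely and properly discontinuously on $\Pi\times\RR^d$, and the quotient is compact if $\Gamma$ is a uniform lattice.
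\end{theorem}

\begin{proof}
Let $K$ act on $\Pi$ as in Theorem \ref{thm:smooth}. The action of $L$ on $L\times_K\Pi$ is smooth, free and proper, with quotient $\Pi/K$. The space $L\times_K\Pi$ is a smooth bundle over $L/K\cong\RR^d$ with fibre $\Pi$, so it is diffeomorphic to $\Pi\times\RR^d$.
\end{proof}

A saturated fusion system $\cF$ need not come from a finite group, but it has a $p$-complete classifying space $B\cF$. The analogue of a free action on a space $\Pi$ is a fibration over $B\cF$ with fibre $\Pi^\wedge_p$ whose total space has finite mod $p$ cohomology.

\begin{theorem}
Let $\cF$ be a saturated fusion system on a finite $p$-group. There are a product $\Pi$ of odd-dimensional spheres and a fibration
\[\Pi^\wedge_p\longrightarrow Y\longrightarrow B\cF\]
such that $H^*(Y;\FF_p)$ is finite dimensional and $\pi_1(B\cF)$ acts trivially on the cohomology of the fibre.
\end{theorem}

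\begin{proof}
Cantarero, Castellana and Morales \cite{CCM} construct, for some $n$, a map $\rho\colon B\cF\to BSU(n)^\wedge_p$ whose homotopy fibre $\Phi$ has finite mod $p$ cohomology. Let $X\simeq\Pi$ be a simply connected finite free $SU(n)$-complex given by Proposition \ref{prop:tower}, and put $B=X/SU(n)$. The spaces in the fibration $\Pi\to B\to BSU(n)$ are simply connected and of finite type. So $p$-completion gives a fibration
\[\Pi^\wedge_p\longrightarrow B^\wedge_p\longrightarrow BSU(n)^\wedge_p.\]
Let $Y$ be its pullback along $\rho$. The action of $\pi_1(B\cF)$ is trivial because $BSU(n)^\wedge_p$ is simply connected. The projection $Y\to B^\wedge_p$ has homotopy fibre $\Phi$, and its base is simply connected with finite mod $p$ cohomology. The Serre spectral sequence shows that $H^*(Y;\FF_p)$ is finite dimensional.
\end{proof}

\end{document}
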